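\documentclass[12pt]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1in]{geometry}
\usepackage{hyperref}

\newcommand\fg{\mathfrak g}
\newcommand\fp{\mathfrak p}
\newcommand\fq{\mathfrak q}
\newcommand\fl{\mathfrak l}
\newcommand\fn{\mathfrak n}
\newcommand\cG{\mathcal G}
\newcommand\cE{\mathcal E}
\newcommand\cR{\mathcal R}
\newcommand\cK{\mathcal K}
\newcommand\cL{\mathcal L}
\newcommand\cS{\mathcal S}
\newcommand\bbR{\mathbb R}
\newcommand\bbZ{\mathbb Z}
\newcommand\bbV{\mathbb V}
\newcommand\sfT{\mathsf T}
\newcommand\sfZ{\mathsf Z}
\newcommand\Ad{\operatorname{Ad}}
\newcommand\ad{\operatorname{ad}}
\newcommand\Fix{\operatorname{Fix}}
\newcommand\dist{\operatorname{dist}}
\newcommand\id{\mathrm{id}}

\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\newtheorem{prop}[thm]{Proposition}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
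\newtheorem{example}[thm]{Example}
\numberwithin{equation}{section}

\begin{document}

\title[Collapsing automorphisms of parabolic geometries]{Collapsing automorphisms and global jet-determination of parabolic geometries}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove a Ferrand--Obata theorem in arbitrary real rank. If iterates of an automorphism of a smooth parabolic geometry of simple type on a closed manifold collapse an open set to a point, then the geometry is a quotient of the universal cover of the flat model. We assume no analyticity, regularity or normality. On every other such closed geometry, no automorphism has a sink, a source, or an isolated point at which its 1-jet is trivial.
\end{abstract}
\maketitle

\section{Introduction}

How much of a geometry can be read off from the behaviour of one automorphism on a small set? We answer this for closed manifolds when the behaviour is of the following kind.

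\begin{defn}
A diffeomorphism $\phi$ of a manifold $M$ is {\em collapsing} if some sequence of iterates $\phi^{n_j}$ converges uniformly to a constant map on some nonempty open subset of $M$.
\end{defn}

In Riemannian conformal geometry, Obata \cite{Ob} and Ferrand \cite{Fe} showed that the round sphere is the only closed manifold with noncompact conformal group. Schoen \cite{Sch} proved the analogue for strictly pseudoconvex CR structures, and Frances \cite{F1} treated all regular parabolic geometries of real rank one. In rank one, a divergent sequence of automorphisms collapses an open set, and this is the source of the rigidity.

In higher rank, noncompactness no longer produces collapse, and there are non-flat closed geometries with essential automorphisms \cite{F3,CCM,E1}. Positive results such as \cite{MP} use analyticity and a special signature. Even when collapse does occur, the rank one arguments break down in two places. A contraction need not force the curvature to vanish anywhere \cite{FM}. And in the smooth category, flatness on an open set has no evident reason to spread.

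The second difficulty also limits what is known about jet-determination. Kruglikov and The \cite{KT} proved that symmetries of regular, normal parabolic geometries are determined by their 2-jets, and, for simple type, by their 1-jets at non-flat points. Building on \v{C}ap--Melnick \cite{CM}, they showed for large classes of geometries that a symmetry with vanishing 1-jet forces flatness on some open set; see also Melnick--Neusser \cite{MN}. Their global conclusions require analyticity. Frances and Melnick \cite[Question 1.5]{FM} asked, for conformal structures, whether compactness can take its place. Global smooth results were obtained for certain projective structures by Nagano--Ochiai \cite{NO}. Closest to our work is that of Erickson \cite{E2}. He produced open sets with trivial holonomy near suitable higher-order fixed points, and deduced global classifications for c-projective, quaternionic and (for non-null isotropy) CR structures.

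Let $(\cG\to M,\omega)$ be a parabolic geometry of type $(G,P)$. Let $X$ be the flag manifold of all conjugates of $\fp$ under inner automorphisms of $\fg$; up to covering, this is $G/P$. Its origin is denoted $o$. We call the geometry {\em standard} if it is flat and its developing map $\widetilde M\to X$ is a covering, so that $M$ is a quotient of the universal cover of the flat model. Our main result is:

\begin{thm}\label{T:main}
Let $\fg$ be simple. A smooth parabolic geometry of type $(G,P)$ on a closed connected manifold that admits a collapsing automorphism is standard.
\end{thm}

For example, a closed pseudo-Riemannian manifold of signature $(p,q)$, $p,q\geq2$, with a collapsing conformal map is conformally covered by $S^p\times S^q$. The theorem fails for open manifolds, and it fails if the constant limit is replaced by a limit of rank one (Example \ref{Ex}).

We deduce Theorem \ref{T:main} from a statement whose hypothesis involves a single point. If an automorphism $\phi$ fixes $x\in M$ and $u\in\cG$ lies over $x$, then $\phi(u)=ua$ for some $a\in P$, the {\em isotropy}. We say that $a$ is {\em attracting} if some sequence of positive powers of $a$ converges to $o$ on a nonempty open subset of $X$.

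\begin{thm}\label{T:jet}
Let $\fg$ be simple and $M$ closed and connected. If an automorphism of a smooth parabolic geometry of type $(G,P)$ on $M$ has a fixed point with attracting isotropy, then the geometry is standard.
\end{thm}

\begin{cor}\label{C:jet}
Let $\fg$ be simple and $M$ closed and connected, and suppose that the geometry is not standard (for instance, not flat). Let $\phi$ be an automorphism fixing $x\in M$.
\begin{enumerate}
\item[(i)] $d_x\phi$ has an eigenvalue of modulus $\geq1$ and an eigenvalue of modulus $\leq1$.
\item[(ii)] If $d_x\phi=\id$, then $x$ lies on a nonconstant curve of fixed points at which $d\phi=\id$.
\item[(iii)] If the geometry is $|1|$-graded, then the isotropy is not $\exp E$ with $E$ in an open $G_0$-orbit of $\fg_1$.
\item[(iv)] If the geometry is parabolic contact, projective, almost c-projective or almost quaternionic, then $d_x\phi=\id$ implies $\phi=\id_M$.
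\end{enumerate}
\end{cor}

The paper is organized as follows. Section \ref{S:flat} describes the dynamics on the flat model. In Section \ref{S:pack} we extract from the compactness of $M$ a boundedness property of developments. In Section \ref{S:basin} this property yields a Liouville-type argument, which shows that the basin of the fixed point is a flat Bruhat cell. In Section \ref{S:global} we show that such cells fit together to fill $M$, which proves Theorem \ref{T:jet}. Theorem \ref{T:main} and Corollary \ref{C:jet} are derived in Section \ref{S:appl}, and Section \ref{S:disc} discusses the limits of the results.

\medskip
{\bf Conventions:} Geometries are $C^\infty$, and complex ones are regarded as real. From now on $\fg$ is simple and $M$ is closed and connected. All manifolds carry auxiliary Riemannian metrics, and {\em bounded} means relatively compact. Paths are piecewise smooth. We also allow paths of finite length on half-open intervals, completed by their limit. The identity component of a group $L$ is $L^0$.

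\section{Parabolic geometries and the flat model}\label{S:flat}

\subsection{Development}

We refer to \cite{CS} for background. The curvature is $K=d\omega+\frac12[\omega,\omega]$. We view the curvature function as a map $\kappa:\cG\to\bigwedge^2\fg^*\otimes\fg$ that vanishes on insertion of $\fp$.

Divide $\cG$ by the kernel of $\Ad|_P$, pass to a finite cover of $M$ over which the structure group is connected, and then enlarge the structure group. A power of $\phi$ lifts, and it still satisfies the hypothesis of Theorem \ref{T:main} or \ref{T:jet} (pass to exponents in one residue class). The conclusion descends. So in proving these theorems we assume that {\em $G$ is the connected adjoint group, $P$ is the normalizer of $\fp$, and $X=G/P$.} The stabilizer of $z\in X$ in $\fg$ is denoted $\fp_z$.

Consider the manifold $\cE=(\cG\times G)/P$, where $P$ acts diagonally on the right, and its two projections
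\[
\alpha:\cE\to M,\qquad \beta:\cE\to X .
\]
The action $\gamma[b,g]=[b,\gamma g]$ makes $\alpha$ a principal $G$-bundle, and $\beta$ is equivariant. If $\omega_G$ is the Maurer--Cartan form, the kernel of $\omega-\omega_G$ descends to a principal connection on $\cE$. Its {\em horizontal} spaces are mapped isomorphically by both $d\alpha$ and $d\beta$. Every path in $M$ has horizontal lifts, whose $\beta$-images are its developments. A path in $X$ has at most one horizontal lift from a given point, but the lift may not exist for all time. From the theory of ODE we have:
\begin{enumerate}
\item[(L.1)] For compact $\cK\subset\cE$ there are $\varepsilon,C>0$ such that every path of length $l\leq\varepsilon$ in $X$ or in $M$ lifts from any point of $\cK$ over its initial point, and the lift has length $\leq Cl$.
\item[(L.2)] Let $c_j\to c$ be paths in $X$ converging piecewise in $C^1$, and let $e_j\to e$ lie over their initial points. If $c$ lifts from $e$, then $c_j$ lifts from $e_j$ for large $j$, and the lifts converge. If all $c_j$ lift from $e_j$ inside one compact set, then $c$ lifts from $e$.
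\end{enumerate}

If $\bbV$ is a $G$-module and $T:\cG\to\bbV$ is $P$-equivariant, then $\widetilde T[b,g]=g\cdot T(b)$ is a $G$-equivariant function on $\cE$. The values of the curvature of the connection at $e\in\cE$ are the values of the bilinear map $\widetilde\kappa(e)$.

An automorphism $\phi$ acts on $\cE$ by $[b,g]\mapsto[\phi(b),g]$. It commutes with $G$, and preserves $\beta$ and the connection. We have $\phi(u)=ua$ if and only if $[u,1]$ is fixed by $\Phi=a\phi$. Note that
\begin{equation}\label{E:Phi}
\beta\circ\Phi=a\circ\beta,\qquad \Phi(\gamma e)=(a\gamma a^{-1})\Phi(e),\qquad \widetilde T\circ\Phi=a\cdot\widetilde T\quad\text{if } T\circ\phi=T .
\end{equation}

\subsection{Open orbits of parabolic subgroups}

We use the following form of the Bruhat decomposition; see \cite{DKV}.

\begin{enumerate}
\item[(B)] Let $\sfT\in\fg$ be $\bbR$-diagonalizable with centralizer $L$. Let $\fn_\sfT$ be the sum of its negative eigenspaces and $N_\sfT=\exp\fn_\sfT$. The parabolic subgroup $Q=LN_\sfT$ has a unique open orbit $W\subset X$. It is connected and dense, and its complement is real algebraic. We have $W=N_\sfT\Sigma$ for a compact connected $L$-orbit $\Sigma$, on which the centre $\mathfrak z(\fl)$ acts trivially. The map $\varpi:W\to\Sigma$, $\nu z\mapsto z$, is a fibre bundle with contractible fibres.
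\end{enumerate}
Consequently, if $d_j\in\exp\mathfrak z(\fl)$ and $\Ad(d_j)\to0$ on $\fn_\sfT$, then $d_j\to\varpi$ in $C^1$ on compact subsets of $W$.

Let $\widehat W$ be the completion of $W$ for the distance defined by lengths of paths inside $W$.

\begin{lemma}\label{L:hat}
The space $\widehat W$ is compact, and the natural map $\widehat W\to X$ has finite fibres.
\end{lemma}

\begin{proof}
By Kurdyka's theorem \cite{Ku}, a bounded semialgebraic set is a finite union of pieces, in each of which any two points $z,z'$ are joined by a path of length at most $C|z-z'|$. Apply this to $W$, after embedding $X$ algebraically in a Euclidean space.
\end{proof}

\subsection{Attracting isotropy}\label{Ss:model}

Let $a\in P$ be attracting. After replacing $a$ by a power, its Jordan decomposition is the value at $t=1$ of a product of commuting one-parameter subgroups of $P$,
\[
a^t=k^t\,e^{tS}\,e^{tE},
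\]
with $\{k^t\}$ bounded, $S$ diagonalizable over $\bbR$, and $E$ nilpotent. Include $E$ in an $\mathfrak{sl}_2$-triple $\{E,H,F\}$ in the reductive centralizer of $\{k^t\}$ and $S$. Let $w\in G$ be the image of $\left(\begin{smallmatrix}0&1\\-1&0\end{smallmatrix}\right)$. If $E=0$, put $H=F=0$ and $w=1$. A computation in $\mathrm{SL}(2,\bbR)$ gives
\begin{equation}\label{E:KAK}
e^{t(S+E)}=e^{F/t}\,\exp\bigl(tS+(\log t)H\bigr)\,w\,e^{F/t},\qquad t>0 .
\end{equation}

By {\em weights} we mean eigenvalues of $S$. We write $\bbV(\mu)$, $\bbV(<\mu)$, etc.\ for the corresponding sums of eigenspaces in a module $\bbV$. Let $\mathfrak j$ be the sum of the non-negative eigenspaces of $H$ in $\fg(0)$. Define
\[
\fq^+=\fg(<0)\oplus\mathfrak j,\qquad \fq^-=\fg(>0)\oplus\mathfrak j,\qquad N=\exp\fg(<0).
\]
Let $Q^\pm$ be the corresponding parabolic subgroups and $W^\pm\subset X$ their open orbits. The centralizer $L$ of $S$ and $H$ is a Levi factor of both. The Jacobson--Morozov filtration depends only on $E$, so both $Q^\pm$ also contain the centralizer of $S$ and $E$. In particular they contain $a^t$.

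\begin{prop}\label{P:model}\
\begin{enumerate}
\item[(a)] As $t\to\pm\infty$, $e^{t(S+E)}$ converges in $C^1$ on compact subsets of $W^\pm$ to a fibre bundle $W^\pm\to\Sigma^\pm$ with contractible fibres. Here $\Sigma^\pm$ is a compact $L^0$-orbit, and the bundle map is equivariant with respect to an automorphism of $L$.
\item[(b)] $\Sigma^+=\{o\}$, so $W^+$ is contractible. For $z\in W^+$, the path $c_z(t)=e^{t(S+E)}z$, $t\geq0$, has finite length. Its limit $\hat o\in\widehat W^+$ does not depend on $z$.
\item[(c)] For $0<s\leq1$, the point $z_s=e^{sF}o$ lies in $W^+$, and $a^tz_s=c_{z_s}(t)=z_{s/(1+st)}$ for $t\geq0$. Moreover $\dist(z_s,X\setminus W^+)\geq \varepsilon s^m$ for some $\varepsilon,m>0$.
\item[(d)] If $S=0$, then $\fq^+\subset\fp$. If $S\neq0$, then $X\setminus(W^+\cup W^-)$ has codimension at least two.
\end{enumerate}
\end{prop}

\begin{proof}
(a) Apply (B) to $\sfT=S+\epsilon H$ with $\epsilon>0$ small. Then $LN_\sfT=wQ^+w^{-1}$, and by \eqref{E:KAK} the limit on $W^+$ is $\varpi\circ w$. For $t\to-\infty$, change the signs of $S,E,F$.

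(b) The bounded group $\{k^t\}$ fixes $o$. Since $a$ is attracting, the open map $\varpi\circ w$ onto the connected manifold $\Sigma^+$ takes the value $o$ on an open set. So $\Sigma^+=\{o\}$, and $L\subset P$. In exponential coordinates on $N_\sfT o$, the element $\exp(tS+(\log t)H)$ is diagonal with entries $e^{\mu t}t^m$, where either $\mu<0$, or $\mu=0$ and $m<0$. By \eqref{E:KAK}, the speed of $c_z$ is integrable. By (a), $e^{t(S+E)}$ shrinks the length of any compact path in $W^+$ to zero, so all $c_z$ have the same limit.

(c) The Borel subgroup of $\mathrm{SL}(2,\bbR)$ fixes $o$. Hence $z_s=e^{E/s}w^{-1}o\in W^+$ and $e^{tE}z_s=z_{s/(1+st)}$. Both $k^t$ and $e^{tS}$ fix $z_s$. The estimate holds because $s\mapsto z_s$ is analytic and $X\setminus W^+$ is algebraic.

(d) If $S=0$, then $H$ is negative on $\fg/\fp$ by (b), so $\fq^+\subset\fp$. Let $S\neq0$. An irreducible component of codimension one of $X\setminus(W^+\cup W^-)$ would be a component of both $X\setminus W^\pm$, hence invariant under both $(Q^\pm)^0$. But $\fg(<0)$ and $\fg(>0)$ generate a nonzero ideal, which is $\fg$. So this component would be $G$-invariant, which is absurd.
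\end{proof}

\section{Boundedness of developments}\label{S:pack}

Let $Q\subset G$ be any parabolic subgroup, and $W\subset X$ its open orbit.

\begin{defn}
Two points of $\beta^{-1}(W)$ are in the same {\em $W$-class} if they are joined by a horizontal path in $\beta^{-1}(W)$. For a class $\cR$, put $\Gamma_\cR=\{\gamma\in G\mid\gamma\cR\cap\cR\neq\emptyset\}$.
\end{defn}

The group $Q$ permutes the classes, and each $\alpha(\cR)$ is open and connected. The next proposition is the only place where the compactness of $M$ is used. Studying an open subset of a Cartan geometry through frames near its boundary is an idea we take from Frances \cite{F2}.

\begin{prop}\label{P:pack}\
\begin{enumerate}
\item[(a)] A family of $W$-classes with pairwise disjoint images in $M$ is finite.
\item[(b)] Suppose that $\Gamma=\Gamma_\cR$ is contained in $Q$. Then $\cR$ is a holonomy bundle of the connection over $\alpha(\cR)$, with holonomy group $\Gamma$. Moreover, $\cR\subset\Gamma\cK$ for some compact $\cK\subset\cE$.
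\end{enumerate}
\end{prop}

\begin{proof}
Let $e_j$ be any sequence in $\beta^{-1}(W)$. We claim that, along a subsequence, there are $f\in\cE$ and $g_j\in G$ such that
\begin{equation}\label{E:pack}
g_jf\ \text{ is in the class of } e_j,\qquad g_j^{-1}e_j\ \text{ is bounded}.
\end{equation}
Since $M$ and $Q\backslash G$ are compact, we can write $e_j=q_jf_j$ with $q_j\in Q$ and $f_j$ in a compact set. Let $\varepsilon$ be given by (L.1) for this set. By Lemma \ref{L:hat}, we may assume that every $\beta(f_j)$ is joined to one point $z\in W$ by a path in $W$ of length $<\varepsilon$. Lifting these paths gives a bounded sequence $f_j'\in\beta^{-1}(z)$, with $f_j'$ in the class of $f_j$. We may assume $f'_j\to f$, and then $\beta(f)=z\in W$. Join $\alpha(f_j')$ to $\alpha(f)$ by paths whose lengths tend to zero. For large $j$, their lifts stay over $W$ and end at $\epsilon_jf$, with $\epsilon_j\to1$ in $G$. Then $g_j=q_j\epsilon_j$ satisfies \eqref{E:pack}.

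Part (a) follows, since the images of all these classes contain $\alpha(f)$.

In (b), $\Gamma$ is the stabilizer of $\cR$, because $Q$ permutes the classes. So the translates $g\cR$ partition $\alpha^{-1}(\alpha(\cR))$. A horizontal path lies in each translate for an open set of times, hence it stays in one of them. This is the first assertion. If the second fails, there are $e_j\in\cR$ whose $\Gamma$-orbits leave every compact set. But \eqref{E:pack} gives $g_1g_j^{-1}\in\Gamma$, and $g_1g_j^{-1}e_j$ is bounded.
\end{proof}

We will combine this with an immediate consequence of the Jordan normal form:
\begin{enumerate}
\item[(V)] If $A$ is an invertible linear map and $\{A^nv\}_{n\in\bbZ}$ is bounded and has $0$ in its closure, then $v=0$.
\end{enumerate}

\section{The basin is a flat cell}\label{S:basin}

In this section and the next, $\phi$ is as in Theorem \ref{T:jet}. We replace it by a power so that its isotropy $a$ is as in \S\ref{Ss:model}. Put $\Phi=a\phi$ and
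\[
\Fix=\{e\in\cE\mid\Phi(e)=e,\ \beta(e)=o\}\neq\emptyset .
\]
A {\em cell} is a section $\sigma:W^+\to\cE$ of $\beta$ whose image is horizontal and bounded. The curvature vanishes along a cell. By (L.1), a cell extends continuously to $\widehat W^+$. Uniqueness of lifts, applied from the terminal point, gives:
\begin{enumerate}
\item[(U)] Let $c$ be a path of finite length in $W^+$ tending to $\xi\in\widehat W^+$. A horizontal lift of $c$ that tends to $\sigma(\xi)$ equals $\sigma\circ c$. In particular, two cells that agree at one point of $\widehat W^+$ are equal.
\end{enumerate}

\begin{thm}\label{T:cell}
For each $e_0\in\Fix$ there is a unique cell $\sigma_{e_0}$ with $\sigma_{e_0}(\hat o)=e_0$. It satisfies $\Phi\circ\sigma_{e_0}=\sigma_{e_0}\circ a$. The set $\alpha(\Fix)$ is finite.
\end{thm}

The proof occupies the rest of this section.

\subsection{Holonomy of the basin}

Write $e_0=[u,1]$. Let $e(s)$, $0\leq s\leq s_0$, be the lift of $s\mapsto z_s$ from $e_0$, with $s_0>0$ small. Then $\Phi(e(s))=e(s/(1+s))$. Let $\cR$ be the $W^+$-class containing the points $e(s)$, $s>0$. Thus $\Phi(\cR)=\cR$. Put $U=\alpha(\cR)$ and $\Gamma=\Gamma_\cR$. The next lemma adapts the loop-shrinking argument of \cite{E2}.

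\begin{lemma}\label{L:hol}
Every compact path in $W^+$ lifts from any point of $\cR$ over its initial point. We have $\Phi^n(e)\to e_0$ for all $e\in\cR$, and $\Gamma\subset N$.
\end{lemma}

\begin{proof}
Suppose $\Phi^n(e)\to e_0$, as holds for $e=e(s_0)$, and let $c$ be a compact path in $W^+$ from $\beta(e)$. The length of $a^nc$ tends to zero. By (L.1), $a^nc$ lifts from $\Phi^n(e)$ for large $n$, and the lifts tend to $e_0$. Applying $\Phi^{-n}$ gives the first two claims.

If $e,\gamma e\in\cR$, then $a^n\gamma a^{-n}\to1$ by \eqref{E:Phi}. So $\gamma-1\in\operatorname{End}(\fg)$ has only negative weights, and hence $\log\gamma\in\ad\fg(<0)$.
\end{proof}

Since $N\subset Q^+$, Proposition \ref{P:pack}(b) applies to $\cR$.

\begin{lemma}\label{L:sc}
The set $U$ is simply connected. Hence $\Gamma$ is connected, and its Lie algebra is spanned by the values of $\widetilde\kappa(e)$, $e\in\cR$.
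\end{lemma}

\begin{proof}
Put $y=\alpha(e(s_0))$ and $z=z_{s_0}$. The unipotent radical of $Q^+$ is transitive on $W^+$ and normalizes $N$, so the $N$-orbits are closed submanifolds of $W^+$. Since $\Gamma\subset N$, the map $\delta:U\to N\backslash W^+$, $\alpha(e)\mapsto N\beta(e)$, is well-defined.

A loop in $U$ at $y$ develops to a path in $W^+$ from $z$ to a point $z'\in Nz$. As $W^+$ is contractible, this path is homotopic with fixed endpoints to a path in $Nz$. Lift all paths of the homotopy from $e(s_0)$. The terminal points stay over $z'$. So our loop is homotopic in $U$ to a loop $\ell$ on which $\delta$ is constant.

The development of $\ell$ has the form $\nu(\tau)z$ with $\nu(\tau)\in N$. Conjugation by $a$ contracts $N$. Hence the lengths of $a^n\nu(\tau)z$ decay exponentially in $n$, and by (L.1) so do those of $\phi^n(\ell)$. On the other hand, Proposition \ref{P:model}(c) and (L.1) show that $U$ contains the ball of radius $\varepsilon' n^{-m}$ about $\phi^n(y)$, for some $\varepsilon'>0$. So $\phi^n(\ell)$ is contractible in $U$ for large $n$, and therefore so is $\ell$. The last statement is the Ambrose--Singer theorem \cite{AS}.
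\end{proof}

\begin{lemma}\label{L:Liou}
Let $f$ be a continuous $\Gamma$-invariant function on the closure $\overline\cR$, with values in a vector space on which $a$ acts linearly. If $f\circ\Phi=a\cdot f$ and $f(e_0)=0$, then $f=0$.
\end{lemma}

\begin{proof}
By Proposition \ref{P:pack}(b), $f$ is bounded on $\cR$. For $e\in\cR$, apply (V) to $a^nf(e)=f(\Phi^ne)$.
\end{proof}

\subsection{Vanishing of the curvature}

The curvature at $u$ need not vanish for local reasons. We measure it by the following nullity space, which is modelled on \v{C}ap's criterion for correspondence spaces \cite{Cap}:
\[
\fp'=\{Y\in\fg\mid \kappa(Y,\cdot)\text{ vanishes to infinite order at }u\}\supset\fp .
\]

\begin{lemma}
The space $\fp'$ is a subalgebra of $\fg$.
\end{lemma}

\begin{proof}
Let $Y,Y'\in\fp'$, put $\zeta=\omega^{-1}(Y)$ and $\zeta'=\omega^{-1}(Y')$, and write $\equiv$ for equality of Taylor series at $u$. We have $\cL_\zeta\omega=\iota_\zeta K-[Y,\omega]\equiv-[Y,\omega]$, so $\cL_\zeta K\equiv-[Y,K]$. Also $[\zeta,\zeta']\equiv\omega^{-1}([Y,Y'])$. Finally,
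$\iota_{[\zeta,\zeta']}K=\cL_\zeta\iota_{\zeta'}K-\iota_{\zeta'}\cL_\zeta K\equiv0$.
\end{proof}

Thus $\fp'$ is parabolic, possibly equal to $\fg$. Let $P'\supset P$ be its normalizer, $o'$ the origin of $G/P'$, and $\beta':\cE\to G/P'$ the map induced by $\beta$. It is essential that the next lemma also holds at boundary points of $\cR$.

\begin{lemma}\label{L:cell'}
We have $\beta'(\overline\cR)\subset No'$, and all weights of $\fg/\fp'$ are negative.
\end{lemma}

\begin{proof}
Let $T=D^r\kappa:\cG\to\bbV=(\fg^*)^{\otimes r}\otimes\bigwedge^2\fg^*\otimes\fg$ be the $r$-th derivative of $\kappa$ along $\omega$-constant vector fields, $r\geq0$. It is $P$-equivariant and $\phi$-invariant. So $T(u)=\widetilde T(e_0)$ is fixed by $a$, and has weight zero. For $e\in\cR$ we have $a^n(\widetilde T(e)-T(u))\to0$. By continuity,
\begin{equation}\label{E:weights}
\widetilde T(e)\in T(u)+\bbV(<0)\qquad\text{for all }e\in\overline\cR .
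\end{equation}
Fix $e\in\overline\cR$ and let $z=\lim_{t\to\infty}e^{tS}\beta(e)$. The tensor $e^{tS}\widetilde T(e)$ vanishes when $\fp_{e^{tS}\beta(e)}$ is inserted in its $\bigwedge^2\fg^*$ factor, and it tends to $T(u)$. Since $r$ is arbitrary, $\fp_z\subset\fp'$. Two conjugate parabolic subalgebras that contain a common parabolic subalgebra are equal, so $z$ projects to $o'$. Thus $e^{tS}\beta'(e)\to o'$, which means $\beta'(e)\in No'$. Since $\beta'(\cR)$ is open, so is $No'$. This gives the second claim.
\end{proof}

\begin{lemma}\label{L:null}
If $e\in\cR$ and $\beta'(e)=\nu o'$ with $\nu\in N$, then $\widetilde\kappa(e)$ vanishes on insertion of $\Ad(\nu)\fp'$.
\end{lemma}

\begin{proof}
For $e\in\overline\cR$ and such a $\nu$, restrict $\nu^{-1}\widetilde\kappa(e)$ to $\fp'\times\fg$. This gives an element of the $P'$-module $\fp'^*\otimes\fg^*\otimes\fg$. It is defined up to the action of $N\cap P'$, which only adds terms of lower weight. Suppose that these elements are not all zero. Let $\mu$ be the largest weight that occurs in any of them, and let $f(e)$ be the component of weight $\mu$.

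Then $f(e)$ does not depend on $\nu$, and $f$ is continuous because $\nu$ can locally be chosen continuously. Using $\gamma\nu$ at $\gamma e$ shows that $f$ is $\Gamma$-invariant. Using $a\nu a^{-1}$ at $\Phi(e)$ shows that $f\circ\Phi=a\cdot f$. Finally, $f(e_0)=0$ by the definition of $\fp'$. Lemma \ref{L:Liou} gives $f=0$, a contradiction.
\end{proof}

\begin{lemma}\label{L:all}
We have $\fp'=\fg$.
\end{lemma}

\begin{proof}
Otherwise, let $\lambda<0$ be the largest weight of $\fg/\fp'$. Then $\fg=\fg(\leq\lambda)+\Ad(\nu)\fp'$ for every $\nu\in N$. For $e\in\cR$, the tensor $\widetilde\kappa(e)$ has no positive weights, by \eqref{E:weights}. So by Lemma \ref{L:null}, its values lie in $\fg(\leq2\lambda)$. Lemma \ref{L:sc} now gives
\begin{equation}\label{E:2l}
\Gamma\subset\exp\fg(\leq2\lambda).
\end{equation}
The normal subgroup $N_\lambda=\exp\fg(\leq\lambda)$ of $N$ has open orbits in $No'$, so it is transitive there. The weight $\lambda$ component of the logarithm defines a surjective homomorphism $\chi:N_\lambda\to(\fg/\fp')(\lambda)$, which vanishes on $N_\lambda\cap P'$. So $f(e)=\chi(\nu)$, where $\beta'(e)=\nu o'$ and $\nu\in N_\lambda$, is a well-defined continuous function on $\overline\cR$. It is $\Gamma$-invariant by \eqref{E:2l}, and it satisfies $f\circ\Phi=a\cdot f$ and $f(e_0)=0$. By Lemma \ref{L:Liou}, $f=0$. This is impossible, because $\beta'(\cR)$ is open.
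\end{proof}

We can now prove Theorem \ref{T:cell}. By Lemmas \ref{L:null} and \ref{L:all}, $U$ is flat. So $\Gamma=\{1\}$ by Lemma \ref{L:sc}, and $\cR$ is a bounded horizontal leaf over $U$ by Proposition \ref{P:pack}(b). The local diffeomorphism $\beta:\cR\to W^+$ has the path lifting property, so it is a diffeomorphism. Let $\sigma_{e_0}$ be its inverse. It is equivariant because $\Phi(\cR)=\cR$, and $\sigma_{e_0}(\hat o)=\lim_{s\to0}e(s)=e_0$. Uniqueness is (U). Lastly, $\phi^n\to\alpha(e_0)$ on $U$, so distinct points of $\alpha(\Fix)$ give disjoint sets $U$. By Proposition \ref{P:pack}(a), there are finitely many. \qed

\section{The cells fill the manifold}\label{S:global}

\subsection{Corners}

Choose a minimal parabolic subgroup $B\subset Q^+$ containing a maximal $\bbR$-split torus of $L$. Its only closed orbit in $X$ is a point $z^*$. Choose $\sfZ$ in the Lie algebra of this torus, with integer eigenvalues that are positive on $\fg/\fp_{z^*}$, and write $s^\sfZ=\exp((\log s)\sfZ)$. As $s\to0$, $s^\sfZ$ contracts an open Bruhat cell $O\ni z^*$ to $z^*$. For $z\in O$, the {\em ray} $s\mapsto s^\sfZ z$, $0\leq s\leq1$, is smooth in $(s,z)$.

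For $b\in B$, the rays of $bO$ are the $b$-translates of these. A ray to a point of $W^+$ lies in $W^+$ for $s>0$. The sets $bO$ cover $X$, because the complement of their union is closed, $B$-invariant and omits $z^*$.

We call the finitely many points of $\widehat W^+$ over $z^*$ the {\em corners}. They are the directions from which $W^+$ reaches $z^*$. The following proposition says that wherever one cell has a corner, all these directions are occupied by cells.

\begin{prop}\label{P:corner}
For every $e\in\Fix$ and all corners $\xi,\xi'$, there is $e'\in\Fix$ with $\sigma_{e'}(\xi')=\sigma_e(\xi)$.
\end{prop}

We first show that this implies Theorem \ref{T:jet}. Let $\cL\subset\cE$ be the union of the compact sets $\sigma_e(\widehat W^+)$, $e\in\Fix$. The curvature vanishes on $\cL$.

Fix $b\in B$ and a point $e^*=\sigma_e(\xi)$, with $\xi$ a corner. For $z\in W^+\cap bO$, the ray to $z$ issues from a corner $\xi(z)$, which is locally constant in $z$. By Proposition \ref{P:corner}, this ray lifts from $e^*$ into a cell that depends only on $\xi(z)$. So all these lifts lie in one compact subset of $\cL$. Since $W^+$ is dense, (L.2) shows that every ray of $bO$ lifts from $e^*$. The terminal points define a smooth section $\tau_{e^*}:bO\to\cL$ of $\beta$. On $W^+\cap bO$ it agrees locally with cells, so it is horizontal everywhere.

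Every point of $\cL$ over $bO$ lies on such a section. Indeed, it is a limit of points $\sigma_e(z_j)$ with $z_j\in W^+\cap bO$ and $\xi(z_j)=\xi$ constant, and these lie on $\tau_{\sigma_e(\xi)}$.

It follows that every compact path in $X$ lifts from any point of $\cL$ over its initial point, and that the lift stays in $\cL$. In particular, no horizontal path leaves $\cL$. Since $M$ is connected, $\alpha(\cL)=M$, and the geometry is flat. A horizontal leaf in $\cL$ is a covering space of $M$, on which $\beta$ is a developing map with the path lifting property. So the geometry is standard.

It remains to prove Proposition \ref{P:corner}. We treat the two cases of Proposition \ref{P:model}(d) separately.

\subsection{The case $S=0$: counting}

Here $z^*=o$. The group $(Q^+\cap P)^0$ fixes each corner, because a path in this group moves points near $o$ along short paths in $W^+$. This group contains $a$, so $\sigma_e(\xi)\in\Fix$ for every $e\in\Fix$ and every corner $\xi$. We must therefore show that the map
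\[
\rho:\Fix\to\Fix,\qquad \rho(e)=\sigma_e(\xi'),
\]
is surjective. By (U), it is injective.

Let $C_a$ be the centralizer of $a$ in $P$. It centralizes $E$, so it lies in $Q^+$. It acts simply transitively on each fibre of $\alpha|_{\Fix}$, and it has finitely many components. By Theorem \ref{T:cell}, $C_a^0$ has finitely many orbits in $\Fix$. For $\gamma\in C_a^0$, the cell $\gamma\circ\sigma_e\circ\gamma^{-1}$ takes the value $\gamma e$ at $\hat o$, so it equals $\sigma_{\gamma e}$. Thus $\rho$ is $C_a^0$-equivariant. An injective equivariant map of a set with finitely many orbits to itself is surjective. \qed

\subsection{The case $S\neq0$: the inverse automorphism}

The attractor $\Sigma^-$ of $a^{-1}$ may have positive dimension, so Theorem \ref{T:cell} need not apply to $\phi^{-1}$. The following lemma replaces it.

\begin{lemma}\label{L:back}
Let $\cR$ be a $W^-$-class that contains a point $e_1=\sigma_e(z_1)$, with $e\in\Fix$.
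\begin{enumerate}
\item[(i)] $\cR$ is a bounded horizontal manifold, and $\beta:\cR\to W^-$ is a finite covering.
\item[(ii)] Every point of $\cR$ over $W^+$ lies on $\sigma_{e'}$ for some $e'\in\Fix$.
\end{enumerate}
\end{lemma}

\begin{proof}
The path $a^tz_1$ lies in $W^+\cap W^-$, so $\Phi(e_1)=\sigma_e(az_1)\in\cR$. Thus $\Phi(\cR)=\cR$. Put $\Gamma=\Gamma_\cR$, and consider the compact set $\cS=\sigma_e(\widehat W^+)\cap\beta^{-1}(\Sigma^-)$.

\smallskip
{\bf Step 1: lifting.} A path in $\Sigma^-$ from $z$ has the form $l(\tau)z$ with $l(\tau)\in L^0$ and $l(0)=1$. It is the limit of the paths $l(\tau)z_j$, for any $z_j\to z$ in $W^+$, and these lift to $\sigma_e$. By (L.2), paths in $\Sigma^-$ lift from all points of $\cS$ and stay in $\cS$.

Call $f\in\cE$ {\em good} if $\Phi^{-n}(f)$ approaches $\cS$ as $n\to\infty$. The point $e_1$ is good. Let $f$ be good, and let $c$ be a compact path in $W^-$ from $\beta(f)$. By Proposition \ref{P:model}(a), every sequence $n\to\infty$ has a subsequence along which $\Phi^{-n}(f)$ converges to a point of $\cS$ and $a^{-n}c$ converges in $C^1$ to a path in $\Sigma^-$. By (L.2), $c$ lifts from $f$ and ends at a good point. So all of $\cR$ is good, and $\beta:\cR\to W^-$ has the path lifting property.

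\smallskip
{\bf Step 2: flatness.} Let $\gamma\in\Gamma$. By Step 1 and \eqref{E:Phi}, the sequence $a^{-n}\gamma a^n$, $n\geq0$, is bounded, and its limit points lie in the compact set $\{g\mid g\cS\cap\cS\neq\emptyset\}$. Boundedness forces $\gamma=\gamma_0\gamma_+$, where $\gamma_+\in\exp\fg(>0)$ and $\gamma_0$ centralizes $S$ and $E$. In particular $\Gamma\subset Q^-$. The sequence is asymptotic to $k^{-n}\gamma_0k^n$, so all the factors $\gamma_0$ lie in one compact set.

Suppose $\widetilde\kappa\neq0$ on $\cR$, and let $f$ be its component of the lowest weight that occurs. Then $f(\gamma e')=\gamma_0f(e')$ for $e'\in\cR$, so $f$ is bounded by Proposition \ref{P:pack}(b). Moreover $a^{-n}f(e')=f(\Phi^{-n}e')\to0$, since $\widetilde\kappa=0$ on $\cS$. By (V), $f=0$, a contradiction. So $\cR$ is a horizontal leaf over $\alpha(\cR)$, and $\beta:\cR\to W^-$ is a covering.

\smallskip
{\bf Step 3: boundedness.} The orbit map $L^0\to W^-$, $l\mapsto lz_1$, lifts to $\cR$ through $\sigma_e$. Its composition with the homotopy equivalence $W^-\to\Sigma^-$ is a fibration whose fibre has finitely many components. So the image of $\pi_1(L^0)$ has finite index in $\pi_1(W^-)$, and the covering is finite.

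It follows that $\Gamma$ is discrete. Indeed, if $\gamma_j\to1$ in $\Gamma$, then a subsequence of $\gamma_je_1$ converges in the leaf topology of $\cR$. Since $\alpha$ is locally injective on $\cR$, this subsequence is eventually constant.

For $\gamma\in\Gamma$, the bounded sequence $a^{-n}\gamma a^n\in\Gamma$ therefore takes finitely many values. So $\gamma$ commutes with a power of $a$, and $\gamma=\gamma_0$. Hence $\Gamma$ is bounded, and so is $\cR$ by Proposition \ref{P:pack}(b). This proves (i).

\smallskip
{\bf Step 4: new fixed points.} The flow $a^t$ on $W^-$ lifts to the covering $\cR$. Its time-one map agrees with $\Phi$ at $e_1$, hence everywhere. Let $f\in\cR$ lie over $z\in W^+$. The path $c_z$ lies in $W^+\cap W^-$ and has finite length. By (i), its lift $f(t)$ from $f$ converges to a point $e'$ over $o$. The points $f(t)$ and $\Phi(f(t))$ are joined by the lift of $\tau\mapsto a^\tau c_z(t)$, $0\leq\tau\leq1$, whose length tends to zero. So $e'\in\Fix$, and (U) gives $f=\sigma_{e'}(z)$.
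\end{proof}

Let $X^\circ=W^+\cup W^-$. Let $\cL^\circ$ be the union of all $\sigma_e(W^+)$, $e\in\Fix$, and of all $W^-$-classes that meet them. By Lemma \ref{L:back}, $\beta:\cL^\circ\to X^\circ$ is a covering for the leaf topology.

Now take $e,\xi,\xi'$ as in Proposition \ref{P:corner}. Choose $z,z'\in W^+\cap O$ so close to $\xi,\xi'$ that their rays issue from these corners. By Proposition \ref{P:model}(d), there is a path $c$ from $z$ to $z'$ in $O\cap X^\circ$. Since $\sfZ\in\fl$, the paths $s^\sfZ c$, $0<s\leq1$, lie in $X^\circ$. Lift this homotopy to $\cL^\circ$ with initial points $\sigma_e(s^\sfZ z)$. The terminal points form a horizontal path over $W^+$, so they lie on one cell $\sigma_{e'}$. As $s\to0$, the length of $s^\sfZ c$ tends to zero. By (L.1), $\sigma_{e'}(\xi')=\sigma_e(\xi)$. This completes the proof of Proposition \ref{P:corner}, and hence of Theorem \ref{T:jet}. \qed

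\section{Application: collapse and 1-jet determinacy}\label{S:appl}

\subsection{Collapsing automorphisms}

We prove Theorem \ref{T:main} by finding a periodic point with attracting isotropy. Let $\phi^{n_j}$ converge uniformly to a constant on an open set $V\neq\emptyset$. Replacing $\phi$ by $\phi^{-1}$ if necessary, we may assume $n_j\to+\infty$. We pass to subsequences freely. Fix $f=[b,1]\in\cE$ over $V$, and choose $g_j\in G$ such that $g_j\phi^{n_j}(f)$ converges to some $f_\infty\in\cE$.

\smallskip
{\bf Step 1: collapse in the model.} For small $Y\in\fg_-$, the path $c_Y(s)=e^{sY}o$, $0\leq s\leq1$, lifts from $f$ to a path over $V$. Let $f_Y$ be its terminal point. We claim that the length of $g_jc_Y$ tends to zero.

If not, take initial arcs of these paths of a small fixed length $\eta$. They are arcs of rational curves of bounded degree. By Crofton's formula, their diameters are at least $\varepsilon\eta$, with $\varepsilon>0$ independent of $j$ and $\eta$. Along their lifts from $g_j\phi^{n_j}(f)$ we have $\dot\alpha=J\dot\beta$ in local coordinates, where the uniformly invertible matrix $J$ varies by $O(\eta)$. So the projections of the lifts to $M$ have diameter at least $\varepsilon'\eta-O(\eta^2)$. But they lie in $\phi^{n_j}(V)$, whose diameter tends to zero. This proves the claim. Hence $g_j\phi^{n_j}(f_Y)\to f_\infty$, and $g_j$ tends to a constant near $o$.

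By the $KAK$ decomposition, $g_j=l_jd_jl_j'$, where $l_j,l_j'$ converge in $G$ and, for some $\sfT$ as in (B), $d_j\in\exp\mathfrak z(\fl)$ and $\Ad(d_j)\to0$ on $\fn_\sfT$. We use the notation of (B). Conjugating $\sfT$ and $d_j$, we may assume $l_j'\to1$. Changing $g_j$ and $f_\infty$, we may assume $l_j=1$. Then $g_j\to\varpi$ on $W$. So $\Sigma$ is a point, and $g_j$ shrinks the length of every compact path in $W$ to zero. Choose $Y$ with $\beta(f_Y)\in W$, and let $\cR$ be the $W$-class of $f_Y$. By (L.1),
\begin{equation}\label{E:coll}
g_j\phi^{n_j}(e)\to f_\infty\qquad\text{for all }e\in\cR .
\end{equation}

We need two facts about an element $\gamma\in G$.
\begin{itemize}
\item If $g_j\gamma g_j^{-1}$ is bounded, then $\gamma\in Q$. Indeed, $\fn_\sfT$ is the set of limits of sequences $Y_j$ with $\Ad(g_j)Y_j\to0$, and $\gamma$ preserves this set.
\item If $g_j\gamma g_j^{-1}\to1$, then $\gamma\in N_\sfT$. Indeed, write $g_j\gamma g_j^{-1}=\nu_jq_j$, with $\nu_j\in N_\sfT$ and $q_j\to1$ in the opposite parabolic. Then $d_j^{-1}q_jd_j\to1$, so $\gamma=\lim d_j^{-1}\nu_jd_j$.
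\end{itemize}
By \eqref{E:coll}, every $\gamma\in\Gamma=\Gamma_\cR$ satisfies $g_j\gamma g_j^{-1}\to1$. So $\Gamma\subset N_\sfT$.

\smallskip
{\bf Step 2: invariance.} Apply Proposition \ref{P:pack}(a) to the classes $\phi^m(\cR)$, $m\geq0$. We obtain $m\geq1$, $e\in\cR$ and $a\in G$ with $a\phi^m(e)\in\cR$. By \eqref{E:coll}, $g_jag_j^{-1}$ converges, so $a\in Q$. Thus $a\phi^m$ preserves $\cR$. We may assume that all $n_j$ have the same residue $r$ modulo $m$. Replace $\phi$, $n_j$, $f_\infty$ by $\phi^m$, $(n_j-r)/m$, $\phi^{-r}(f_\infty)$. Now \eqref{E:coll} still holds, $\Phi=a\phi$ preserves $\cR$, and $a$ normalizes $\Gamma$.

\smallskip
{\bf Step 3: a fixed point.} By Proposition \ref{P:pack}(b), $\Phi^n(e)=\gamma_nf_n$ with $\gamma_n\in\Gamma$ and $f_n$ bounded. Comparison with \eqref{E:coll} shows that $\gamma_{n_j}^{-1}a^{n_j}g_j^{-1}$ is bounded. Hence
\[
\gamma_{n_j}^{-1}\,(a^{n_j}\gamma a^{-n_j})\,\gamma_{n_j}\to1\qquad\text{for all }\gamma\in\Gamma .
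\]
Let $\Gamma'\subset N_\sfT$ be the Zariski closure of $\Gamma$. Its abelianization is a vector space spanned by the image of $\Gamma$, so $a^{n_j}\to0$ on it. Since $\Gamma'$ is unipotent, all eigenvalues of $a$ on its Lie algebra have modulus $<1$.

Now $\gamma_{n+1}=(a\gamma_na^{-1})\gamma_n'$, where $\gamma_n'\in\Gamma$ is bounded because $\Phi(f_n)=\gamma_n'f_{n+1}$. Conjugation by $a$ contracts $\Gamma'$ exponentially, so $\gamma_n$ is bounded for $n\geq0$. We may therefore assume $a^{n_j}g_j^{-1}\to g\in G$. Then $\Phi^{n_j}\to e_0=gf_\infty$ on $\cR$, and $\Phi(e_0)=\lim\Phi^{n_j}(\Phi e)=e_0$. Also $a^{n_j}\to\beta(e_0)$ on $W$. Writing $e_0=[u,g']$, we see that $g'^{-1}ag'$ is the isotropy of $\phi$ at $u$, and that it is attracting. Theorem \ref{T:jet} finishes the proof. \qed

\subsection{1-jet determinacy}

We now prove Corollary \ref{C:jet}. Let $a$ be the isotropy at $u$, regarded as an automorphism of $\fg$. The differential $d_x\phi$ is conjugate to the action of $a$ on $\fg/\fp=T_oX$. If (i) fails, then $a$ or $a^{-1}$ is attracting, contrary to Theorem \ref{T:jet}.

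Suppose $d_x\phi=\id$. The $G_0$-component of $a$ is then trivial on $\fg_-$, hence on $\fg$. So $a=\exp E$ with $E\in\fp_+$ and $[E,\fg]\subset\fp$. By \cite[Prop.\ 2.2]{KT}, $E$ lies in the top graded component of $\fg$.

We claim that the centralizer of $E$ is not contained in $\fp$. Otherwise $E\neq0$, and we include it in a triple $\{E,H,F\}$. The non-negative eigenspaces of $H$ lie in $[E,\fg]+\ker\ad_E\subset\fp$. So $H$ is negative on $\fg/\fp$, and \eqref{E:KAK} with $S=0$ shows that $a$ is attracting, a contradiction.

Let $Y\notin\fp$ commute with $E$. The integral curve of $\omega^{-1}(Y)$ through $u$ consists of frames at which $\phi$ has isotropy $a$, as observed in \cite{CM}. This proves (ii).

In the $|1|$-graded case, the centralizer of $E$ in $\fg_{-1}$ is the annihilator of $[\fg_0,E]\subset\fg_1$ under the Killing form. It is zero when the orbit of $E$ is open, which gives (iii). For the three projective types in (iv), every nonzero $E$ has an open orbit. For a contact grading, $\ad_E$ is injective on $\fg_-$ for every nonzero $E\in\fg_2$. So in the cases of (iv) we have $E=0$, and hence $\phi=\id_M$. \qed

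\section{Discussion and outlook}\label{S:disc}

\subsection{Sharpness}

\begin{example}\label{Ex}
Following Frances \cite{F3}, consider on $\bbR^4$ the metric
\[
2\,dx_1dx_2+2\,dx_3dx_4+x_3^2\,dx_1^2 .
\]
It is Ricci-flat with nowhere vanishing curvature, so it is nowhere conformally flat. The maps $\delta_{p,q}=\operatorname{diag}(e^{-p},e^{-p-2q},e^{-q},e^{-2p-q})$ are homotheties. Since $\delta_{1,1}$ is a contraction, compactness is needed even for the flatness of the basin. On the closed manifold $(\bbR^4\setminus\{0\})/\langle\delta_{1,1}\rangle$, the iterates of $\delta_{1,0}$ converge on the dense open set $\{x_3\neq0\}$ to a map of rank one. So in Theorem \ref{T:main}, collapse to a point cannot be weakened to collapse to a curve.
\end{example}

\subsection{Non-isolated higher-order fixed points}

In the question of Frances and Melnick mentioned in the Introduction, the isotropy is $k\exp E$, where $k$ is elliptic and commutes with a nonzero $E\in\fg_1\cong\bbR^{p,q}$. If $E$ is not null, this isotropy is attracting. Theorem \ref{T:jet} then answers the question affirmatively in every signature, and also identifies the universal cover of the manifold. Our method does not settle the null case. More generally, it does not cover automorphisms whose 1-jet is trivial along a submanifold of positive dimension. What is missing is the lifting of paths along that submanifold, which in Lemma \ref{L:back} was supplied by a cell that had already been constructed.

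\subsection{General sequences}

In Section \ref{S:appl} we used that the collapsing sequence consists of iterates of one automorphism. This includes sequences taken from a flow. We expect Theorem \ref{T:main} to hold for arbitrary sequences of automorphisms, as it does for regular geometries of rank one \cite{F1}, but we have not proved this.

\end{document}
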